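\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\m}{\mathfrak m}
\newcommand{\ra}{\rightarrow}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\FF}{\mathsf F}
\newcommand{\VV}{\mathsf V}
\newcommand{\tate}{\widehat H^{\ast}}

\title{String orientations at all chromatic heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Spin manifolds satisfy Poincar\'e duality in real $K$-theory, and string manifolds satisfy it in topological modular forms. We continue this progression to every chromatic height. Let $E$ be a Lubin--Tate theory of height $n$ with algebraically closed residue field of characteristic $p$, and let $G$ be a finite subgroup of the Morava stabilizer group. We prove that the Thom spectrum of the Wilson space $\Omega^\infty\Sigma^{2k}MU$ admits an $E_\infty$ map to $E^{hG}$ whenever $k\geq n+1$. If $p$ divides $|G|$, there is not even a Thom class for $k\leq n$, and the obstruction is a single Steenrod operation. In particular, a complex bundle with $c_1=\dots=c_n=0$, over a finite complex with torsion-free cohomology, is $E^{hG}$-orientable.
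\end{abstract}

\maketitle

\section{Introduction}

Each of the first few connected covers of $BO$ comes with a cohomology theory in which its bundles have Thom classes:
\[
MSO\ra H\ZZ,\qquad MSpin\ra KO,\qquad MString\ra TMF.
\]
The second of these orientations is due to Atiyah, Bott, and Shapiro~\cite{abs}. The third is due to Ando, Hopkins, and Rezk~\cite{ahr}, following the work of Ando, Hopkins, and Strickland on the theorem of the cube~\cite{ahs}. The three targets have chromatic heights $0$, $1$, and $2$. The complex bundles with $c_1=0$ are spin, and the bundles that lift to $BU\langle 6\rangle$ are string.

Douglas, Henriques, and Hill~\cite{dhh} pointed out that the same progression can be seen in ordinary cohomology. For oriented, spin, and string manifolds, modulo $2$ Poincar\'e duality is linear over the subalgebras $\A(0)$, $\A(1)$, and $\A(2)$ of the Steenrod algebra, because these subalgebras annihilate the Thom class. They also showed that the next cover $BO\langle 9\rangle$, which classifies 5-brane structures, gives a duality over $\A(3)$. It is natural to ask which cohomology theory goes with $\A(3)$, or with $\A(n)$, and which manifolds it orients. See~\cite{abdallah} for a recent form of the question at height three.

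The natural targets are the higher real $K$-theories $E^{hG}$ of Hopkins and Miller. Here $E$ is a Lubin--Tate theory of height $n$ at a prime $p$, and $G$ is a finite group of automorphisms of its formal group. At heights one and two these are forms of completed $KO$ and $TMF$. Hovey~\cite{hovey} asked whether the higher covers of $BO$ orient these theories, and showed that they do not when $n=p-1$ and $p>3$. Hovey and Ravenel~\cite{hr} proposed using Wilson spaces, the spaces in the $\Omega$-spectrum for complex cobordism, in place of connected covers. Chatham~\cite{chatham} answered their question at height $p-1$ by constructing a unital map of spectra. At general heights, the orientations known to us apply to sufficiently divisible multiples of a bundle~\cite{kw,bc,dls}.

In this paper we construct orientations from Wilson spaces for all $p$, $n$, and $G$, we make them multiplicative, and we determine exactly when they exist. Let $MW(k)$ be the Thom spectrum of
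\[
W(k)=\Omega^\infty\Sigma^{2k}MU\longrightarrow\Omega^\infty\Sigma^{2k}ku=BU\langle 2k\rangle .
\]
Our main result, Theorem~\ref{thm-main} together with Corollary~\ref{cor-sharp}, is as follows.
\begin{quote}
\emph{Let $E$ have algebraically closed residue field. If $k\geq n+1$, there is a map of $E_\infty$ rings $MW(k)\ra E^{hG}$. If $k\leq n$ and $p$ divides $|G|$, there is no unital map of spectra $MW(k)\ra E^{hG}$.}
\end{quote}
At the prime $2$, the condition $k\geq n+1$ holds exactly when $\A(n)$ annihilates the Thom class. Thus for these structures the obstruction of~\cite{dhh} is the only one. For $n=1$ and $n=2$ the result recovers Thom classes for $BSU$ and $BU\langle 6\rangle$. For $n\geq 3$ the passage to Wilson spaces cannot be avoided, since no connected cover of $BO$ orients $E^{hG}$ when $p$ divides $|G|$.

The proof uses the chromatic Nullstellensatz of Burklund, Schlank, and Yuan~\cite{bsy} and the Hopf ring of Ravenel and Wilson~\cite{rw-hopf}. These reduce the problem to a question about the graded ring that classifies homomorphisms out of a formal group of height $n$. The new ingredient is that this ring is projective over $G$ in all weights at least $n$. We obtain $E_\infty$ maps only over an algebraically closed residue field, though Thom classes descend to finite fields. We classify the maps but do not single out a preferred one.

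Section~\ref{sec-main} constructs the orientations, proves that the bound on $k$ is sharp, and derives a recognition principle in terms of Chern classes. Section~\ref{sec-examples} contains examples, including manifolds that lie on each side of the bound. The appendix proves the algebraic projectivity theorem.

\section{Wilson structures and higher real orientations} \label{sec-main}

Throughout, $\kappa$ is an algebraically closed field of characteristic $p$, and $\Gamma$ is the Honda formal group law over $\kappa$, with $[p](x)=x^{p^n}$ and $n\geq1$. We write $E$ for the associated Lubin--Tate theory and $\m=(p,u_1,\dots,u_{n-1})$ for the maximal ideal of $E_0$. The group $\Aut(\Gamma)$ acts on $E$ by $E_\infty$ maps~\cite{gh}, and it acts trivially on $E_0/\m=\kappa$. We fix a finite subgroup $G\subset\Aut(\Gamma)$ and put $EO=E^{hG}$.

For a space $X$, let $E[X]=L_{K(n)}(E\wedge X_+)$. If the $p$-local homology of $X$ is free, even, and of finite type, we put $K_0X=\pi_0E[X]/\m$. This vector space has a skeletal filtration with associated graded $H_\ast(X;\kappa)$, and its dual is $K^0X=E^0X/\m$. We use the same notation for Thom spectra over $X$.

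\begin{defn}
Let $MU\ra ku$ be the orientation for which the Euler class of a line bundle $L$ is $L-1$. For $k\geq1$, the composite $\Sigma^{2k}MU\ra\Sigma^{2k}ku\ra ku$ defines a virtual bundle $\xi_k$ on $W(k)=\Omega^\infty\Sigma^{2k}MU$, with $E_\infty$ Thom spectrum $MW(k)$. A \emph{Wilson structure of level $k$} on a stable real vector bundle is a lift of its classifying map to $W(k)$.
\end{defn}

\noindent The basic example is the bundle
\[
V_k=(L_1-1)\otimes\dots\otimes(L_k-1)
\]
on $(\CP^\infty)^k$. The product of the cobordism Euler classes of the $L_i$ is a Wilson structure of level $k$ on it.

Since $MU_{(p)}$ is a sum of even suspensions of $BP$, we mostly work with the spaces $Y_k=\Omega^\infty\Sigma^{2k}BP$. For $k\geq1$, Wilson~\cite{wilson} showed that the $p$-local homology of $Y_k$ is free and even, and that $H_\ast(Y_k;\F_p)$ is a polynomial algebra. Hence $K_0Y_k$ is a bicommutative Hopf algebra with an action of $G$, and it is polynomial as an algebra. Let $Q_k$ be its module of indecomposables, and let
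\[
U_k=\Hom_{\kappa\text{-alg}}(K_0Y_k,\kappa)
\]
be its group of points. We will show first that $U_k$ has no higher cohomology for $k\geq n+1$, and then that these groups contain all the obstructions.

\begin{prop} \label{prop-projective}
For $k\geq n$, the $\kappa G$-module $Q_k$ is projective.
\end{prop}

\begin{proof}
Let $F$ be the formal group law of $BP$. By~\cite[Section 4]{rw-hopf}, the Hopf ring $E_\ast Y_\ast$ is freely generated by $BP^\ast$ and by the classes coming from the orientation $\CP^\infty\ra Y_1$, subject to the relation comparing the two formal group laws. Pass to indecomposables (compare~\cite[Section 16]{bjw}) and reduce modulo $\m$. It follows that $Q_k$ is the weight $k$ part of the graded ring
\[
A=(BP^\ast\otimes\kappa)[\beta_1,\beta_2,\dots]\big/\big(b(x+_\Gamma y)=b(x)+_Fb(y)\big),\qquad b(x)=\sum\beta_ix^i .
\]
Here $\beta_i$ has weight $1$ and $BP^{2j}$ has weight $j$. The ring $A$ classifies homomorphisms $b\colon\Gamma\ra F$. The group $G$ fixes $BP^\ast$, and it acts on $K_0\CP^\infty$ by changes of coordinate, so it acts on $A$ by precomposition.

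Theorem~\ref{thm-free} in the appendix says that $A_k$ is free over every subgroup of $G$ of order $p$ when $k\geq n$. The group $G$ lies in a division algebra, so it has no subgroup $C_p\times C_p$. By Chouinard's theorem~\cite{chouinard}, a $\kappa G$-module is projective if it is projective over every elementary abelian $p$-subgroup.
\end{proof}

\begin{prop} \label{prop-acyclic}
For $k\geq n+1$ and $s>0$, we have $H^s(G;U_k)=0$.
\end{prop}

\begin{proof}
The ring $H_\ast(Y_{k-1};\F_p)$ is polynomial on even classes. The bar spectral sequence therefore shows that the homology of the next space in the spectrum is exterior on their suspensions. A second application shows that $H^\ast(Y_k;\F_p)$ is polynomial, and that double suspension maps the indecomposables of $H_\ast(Y_{k-1};\F_p)$ isomorphically to the primitives of $H_\ast(Y_k;\F_p)$.

Put $H=K_0Y_k$, and let $P$ be its space of primitives. Using the skeletal filtration, we conclude that the dual of $H$ is a power series ring, and that double suspension identifies $P$ with the tensor product of $Q_{k-1}$ and a one-dimensional representation. By Proposition~\ref{prop-projective}, $P$ is a projective $\kappa G$-module.

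Bicommutative Hopf algebras over $\kappa$ form an abelian category. Since $\kappa$ is algebraically closed, the functor $T=\Hom_{\kappa\text{-alg}}(-,\kappa)$ is exact on this category~\cite[III, \S3]{dg}. Let $H(j)\subset H$ be the kernel of the $j$-th power of the Verschiebung. The Verschiebung of $H$ is locally nilpotent, and it is surjective because the dual of $H$ is a power series ring. So $H$ is the union of the $H(j)$, and each $H(j+1)/\!/H(j)$ is a Frobenius twist of $H(1)$.

The Hopf algebra $H(1)$ is the restricted enveloping algebra of $P$. It is the cokernel of the injection $\Sym(P^{(p)})\ra\Sym(P)$ given by $y\mapsto y^p-y^{[p]}$, where $P^{(p)}$ is the Frobenius twist. We obtain an exact sequence of $G$-modules
\[
0\ra T(H(1))\ra\Hom_\kappa(P,\kappa)\ra\Hom_\kappa(P^{(p)},\kappa)\ra0 .
\]
The last two terms are projective $\kappa G$-modules, so the Tate cohomology of $T(H(1))$ vanishes. Thus $U_k=\lim T(H(j))$ is the limit of a tower of surjections whose kernels have no higher cohomology. The invariants also form a tower of surjections, and the Milnor sequence gives the result.
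\end{proof}

We now relate $U_k$ to the spectrum of units $gl_1E$. Maps $M\ra gl_1E$ from a connective spectrum correspond to $E_\infty$ $E$-algebra maps $E[\Omega^\infty M]\ra E$. Given such a map $\varphi$, the Thom spectrum of $\Sigma\varphi\colon\Sigma M\ra bgl_1E$ is the tensor product $E\otimes_{E[\Omega^\infty M]}E$, formed using $\varphi$ on one side and the augmentation on the other~\cite{abghr}. Tensor products of algebras are taken $K(n)$-locally.

Call a $K(n)$-local $E_\infty$ $E$-algebra $R$ \emph{polynomial} if $\pi_\ast R$ is even and $\pi_0R$ is the $\m$-adic completion of a polynomial $E_0$-algebra on countably many generators. For example $E[Y_k]$ is polynomial. We use the following two results.
\begin{enumerate}
\item[(N)] A map from a connected spectrum to $bgl_1E$ is null if its Thom spectrum is $K(n)$-locally nonzero~\cite[Section 8]{bsy}.
\item[(C)] Let $R$ be the free $K(n)$-local $E_\infty$ $E$-algebra on countably many classes of degree zero. Then $R$ is polynomial~\cite{strickland-sym}, and every $E_0$-algebra map $\pi_0R\ra\kappa$ is the reduction of an $E_\infty$ $E$-algebra map $R\ra E$. The second assertion is the cofreeness theorem for $E_0$~\cite[Section 3]{bsy}.
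\end{enumerate}

\begin{lem} \label{lem-nonzero}
Let $R'\ra R$ and $\varphi\colon R'\ra E$ be $E_\infty$ $E$-algebra maps, with $R'$ and $R$ polynomial. Suppose that the reduction $\pi_0R'\ra\kappa$ of $\varphi$ extends to a ring map $\chi\colon\pi_0R\ra\kappa$. Then $R\otimes_{R'}E\neq0$.
\end{lem}

\begin{proof}
Choose polynomial generators $a_i$ of $\pi_0R'$ in the kernel of $\varphi$. The map $\varphi$ extends over each cofiber $R'/a_i$. Multiplying these extensions gives an $R'$-module map
\[
\operatorname{colim}_l\,R'/(a_1,\dots,a_l)\ra E,
\]
where the quotient denotes the tensor product of the cofibers. This map is an equivalence modulo $\m$, and so it is a $K(n)$-equivalence. If $a_i'$ is the image of $a_i$ in $\pi_0R$, then the reduction of $R\otimes_{R'}E$ modulo $\m$ is the colimit of the modules $R/(\m,a'_1,\dots,a'_l)$.

Choose polynomial generators $y_j$ of $\pi_0R$ in the kernel of $\chi$. Since $\chi(a_i')=0$, the elements $a'_1,\dots,a'_l$ lie in the ideal $(\m,y_1,\dots,y_N)$ for some $N$. The module $R/(\m,y_1,\dots,y_N)$ is a nonzero quotient of an even $E_\infty$ ring by a regular sequence, so it has a unital $R$-linear product~\cite{strickland-prod}. It therefore receives a unital map from $R/(\m,a'_1,\dots,a'_l)$. Hence the unit is nonzero at every stage of the colimit.
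\end{proof}

\begin{prop} \label{prop-units}
For $k\geq1$ we have $[\Sigma^{2k}BP,bgl_1E]=0$, and reduction modulo $\m$ is an isomorphism of $G$-modules $[\Sigma^{2k}BP,gl_1E]\ra U_k$.
\end{prop}

\begin{proof}
Write $M=\Sigma^{2k}BP$ and $Y=Y_k$. The space $Y$ is simply connected and has free, even homology. So for any map $M\ra bgl_1E$, the Atiyah--Hirzebruch spectral sequence of the Thom spectrum collapses, and the Thom spectrum is a nonzero free $E$-module. The first claim follows from (N).

The reduction map takes $\varphi$ to the class of $\Omega^\infty\varphi$ in $K^0Y$, so it is an equivariant homomorphism. If $\varphi$ reduces to the augmentation, apply Lemma~\ref{lem-nonzero} with $R'=E[Y]$ and $R=E$. It shows that the Thom spectrum of $\Sigma\varphi$ is nonzero, and so $\varphi$ is null by (N).

For surjectivity, let $\chi\in U_k$. The counit $\Sigma^\infty Y\ra M$ is surjective on homotopy groups, so its fiber $M'$ is connective. The counit induces a map
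\[
R'=E[\Omega^\infty\Sigma^\infty Y]\ra R=E[Y],
\]
which is surjective on $\pi_0$. By the multiplicative Snaith splitting~\cite[Chapter VII]{lms}, $R'$ is the free algebra on $E\wedge\Sigma^\infty Y$, which is a free $E$-module on even classes. By (C), the restriction of $\chi$ to $\pi_0R'$ is the reduction of a map $\varphi'\colon R'\ra E$. We regard $\varphi'$ also as a map $\Sigma^\infty Y\ra gl_1E$.

The functor $E[\Omega^\infty-]$ preserves pushouts of connective spectra, so
\[
R\otimes_{R'}E\simeq E\otimes_{E[\Omega^\infty M']}E .
\]
The left side is nonzero by Lemma~\ref{lem-nonzero}. The right side is the Thom spectrum of the suspension of $\varphi'|_{M'}$. By (N), this restriction is null. Hence $\varphi'$ factors through a map $M\ra gl_1E$, and the reduction of that map is $\chi$.
\end{proof}

\begin{thm} \label{thm-main}
If $k\geq n+1$, then every map of spectra $\Sigma^{2k}MU\ra bgl_1EO$ is null, and there is a map of $E_\infty$ rings
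\[
MW(k)\ra EO .
\]
The homotopy classes of such $E_\infty$ maps are in bijection with the $G$-invariant $\kappa$-algebra maps $K_0MW(k)\ra\kappa$.
\end{thm}

\begin{proof}
The spectrum $bgl_1EO$ is the connected cover of $(bgl_1E)^{hG}$, so
\[
\Map(\Sigma^{2k}BP,bgl_1EO)\simeq\Map(\Sigma^{2k}BP,bgl_1E)^{hG}.
\]
By Proposition~\ref{prop-units}, the space $\Map(\Sigma^{2k}BP,bgl_1E)$ has $\pi_{2j}=0$ and $\pi_{2j+1}=U_{k+j}$ for $j\geq0$. By Proposition~\ref{prop-acyclic}, the homotopy fixed point spectral sequence is concentrated on the zero line. Therefore
\[
[\Sigma^{2k}BP,bgl_1EO]=0,\qquad[\Sigma^{2k}BP,gl_1EO]=U_k^G .
\]
The positive homotopy groups of $gl_1EO$ are $p$-local, and $\Sigma^{2k}MU_{(p)}$ is a sum of spectra $\Sigma^{2l}BP$ with $l\geq k$. This proves the first claim. It also identifies $[\Sigma^{2k}MU,gl_1EO]$ with $U^G$, where $U=\Hom_{\kappa\text{-alg}}(K_0W(k),\kappa)$.

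The space of $E_\infty$ maps $MW(k)\ra EO$ is the space of nullhomotopies of the composite $\Sigma^{2k}MU\ra bgl_1S\ra bgl_1EO$ determined by $\xi_k$~\cite{abghr}. It is therefore nonempty, and its components form a torsor under $U^G$. By the Thom isomorphism, the $\kappa$-algebra maps $K_0MW(k)\ra\kappa$ form a torsor under $U$. So reduction modulo $\m$ is a map of $U^G$-torsors onto the invariant ones, and it is a bijection.
\end{proof}

The underlying Thom class does not require an algebraically closed field. Let $E_n$ be the Lubin--Tate theory of $\Gamma$ over $\F_q$, where $q=p^n$.

\begin{cor} \label{cor-duality}
Let $G'$ be any finite subgroup of $\Aut(\Gamma)\rtimes\operatorname{Gal}(\F_q/\F_p)$. Every bundle with a Wilson structure of level $n+1$ is $E_n^{hG'}$-orientable. In particular, a closed manifold whose tangent bundle has such a structure satisfies Poincar\'e duality in $E_n^{hG'}$-cohomology.
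\end{cor}

\begin{proof}
Take $\kappa=\overline\F_p$ and $G=G'\cap\Aut(\Gamma)$, and let $S_q\ra S_\kappa$ be the map of spherical Witt vectors. There is a $G$-equivariant equivalence $E\simeq L_{K(n)}(E_n\otimes_{S_q}S_\kappa)$. Moreover $S_\kappa$ is the completion of a free $S_q$-module with the unit as a basis element. Projecting onto that element gives a unital $G$-map $E\ra E_n$. So Theorem~\ref{thm-main} provides a Thom class $u$ in $E_n^{hG}$-cohomology.

Choose a Witt vector $a$ of $\F_q$ whose $G'/G$-conjugates sum to $1$. The transfer of $au$ is a class in $E_n^{hG'}$-cohomology. Its restriction to a fiber maps to $1\in\pi_0E_n$, and so is a unit.
\end{proof}

We turn to obstructions. Suppose that $G$ contains an element $g$ of order $p$. The endomorphism $g-1$ of $\Gamma$ generates the maximal ideal of $\ZZ_p[g]\cong\ZZ_p[\zeta_p]$, so it is an isogeny of height
\[
d=n/(p-1).
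\]
Thus $d$ is an integer, and $g(x)=x+tx^{p^d}+\cdots$ with $t\neq0$. Write $s_j(V)$ for the sum of the $j$-th powers of the Chern roots of $V$.

\begin{prop} \label{prop-obstruction}
Suppose that $p$ divides $|G|$. Let $X$ be a connected complex of finite type whose integral cohomology is torsion-free and generated by $H^2$. If a virtual sum of line bundles $V=\sum\epsilon_i(L_i-1)$ on $X$ is $EO$-orientable, then $s_{p^d-1}(V)=0$ in $H^\ast(X;\F_p)$.
\end{prop}

\begin{proof}
Let $x_i\in K^0X$ be the Euler class of $L_i$, and let $u$ be the complex Thom class of $V$. Then
\[
g(u)/u=\prod_i\big(g(x_i)/x_i\big)^{\epsilon_i}=1+t\,s_{p^d-1}(V)+\cdots,
\]
where the omitted terms have filtration at least $2p^d$. An $EO$-orientation gives a unit $h\in K^0X$ such that $hu$ is invariant, so that $g(u)/u=h/g(h)$. But $K^0X$ is topologically generated by Euler classes of line bundles. Hence $g(h)-h$ has filtration at least $2p^d$.
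\end{proof}

\begin{cor} \label{cor-sharp}
Suppose that $p$ divides $|G|$. Then $V_k$ is $EO$-orientable if and only if $k\geq n+1$. The same holds for $\xi_k$.
\end{cor}

\begin{proof}
The bundle $V_k$ is pulled back from $\xi_k$. By Theorem~\ref{thm-main}, it remains to show that $s_j(V_k)\neq0$ modulo $p$ when $j=p^d-1$ and $k\leq n$. By inclusion-exclusion, $s_j(V_k)$ is the sum of those terms of $(x_1+\dots+x_k)^j$ that involve every variable. The base $p$ expansion of $j$ writes it as a sum of $d(p-1)=n$ powers of $p$. Divide these powers into $k$ nonempty groups, with sums $j_1,\dots,j_k$. Adding the $j_i$ produces no carries, so the coefficient of $x_1^{j_1}\cdots x_k^{j_k}$ is prime to $p$.
\end{proof}

\begin{remark}
As in~\cite{dhh}, let $\A(d)$ be generated by $Sq^1,\dots,Sq^{2^d}$ if $p=2$, and by $\beta,\mathcal P^1,\dots,\mathcal P^{p^{d-1}}$ if $p$ is odd. This algebra contains the Milnor basis element $\mathcal P(0,\dots,0,1)$ of degree $2(p^d-1)$, which at $p=2$ means $Sq(0,\dots,0,2)$. That operation multiplies a complex Thom class by $s_{p^d-1}$, so it is nonzero on the Thom class of $\xi_k$ for $k\leq n$. On the other hand, the modulo $p$ Chern classes $c_i$ with $0<i<p^d$ vanish on $BU\langle 2n+2\rangle$~\cite{stong,singer}. So when $p$ divides $|G|$, the bundle $\xi_k$ is $EO$-orientable exactly when the positive-degree part of $\A(d)$ annihilates its Thom class. At $p=2$ we have $d=n$.
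\end{remark}

The next proposition combines Corollary~\ref{cor-sharp} with Hovey's observation~\cite{hovey} that the Whitehead tower stabilizes $K(n)$-locally.

\begin{prop} \label{prop-whitehead}
Suppose that $n\geq3$ and that $p$ divides $|G|$. Then there is no $k$ for which the universal bundle on $BU\langle 2k\rangle$ or on $BO\langle k\rangle$ is $EO$-orientable.
\end{prop}

\begin{proof}
Orientability passes to higher covers, and $BU\langle 2k\rangle$ maps to $BO\langle 2k\rangle$. So it suffices to consider $BU\langle 2k\rangle$ with $k\geq n$. The fiber of $BU\langle 2k\rangle\ra BU\langle 2n\rangle$ is built from finitely many spaces $K(\ZZ,j)$ with $j\geq2n-1\geq n+2$. These spaces are $K(n)$-acyclic~\cite{rw-em}, so $MU\langle 2k\rangle\ra MU\langle 2n\rangle$ is a $K(n)$-equivalence. Since $EO$ is $K(n)$-local, a Thom class on $BU\langle 2k\rangle$ would extend to $BU\langle 2n\rangle$. It would then orient $V_n$, contrary to Corollary~\ref{cor-sharp}.
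\end{proof}

In the absence of torsion, Wilson structures can be recognized from characteristic classes. The following holds for every $G$, and also with $E_n^{hG'}$ in place of $EO$.

\begin{prop} \label{prop-chern}
Let $X$ be a finite connected complex with torsion-free integral cohomology. A complex bundle $V$ on $X$ with $c_1(V)=\dots=c_n(V)=0$ is $EO$-orientable. If $p$ is odd, so is an oriented real bundle $V$ whose Pontryagin classes $p_j(V)$ vanish for $0<2j\leq n$.
\end{prop}

\begin{proof}
The obstruction to lifting a complex bundle from $BU\langle 2j\rangle$ to $BU\langle 2j+2\rangle$ is an integral class whose rationalization is the Chern character component $ch_j$. These classes vanish for $1\leq j\leq n$, so $V$ lifts to $ku^{2n+2}(X)$. The Atiyah--Hirzebruch spectral sequences of $X$ for $MU$ and $ku$ collapse, and $MU_\ast\ra ku_\ast$ is surjective. Hence $V$ lifts further to $MU^{2n+2}(X)$, which is a Wilson structure of level $n+1$.

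In the real case, the first part applies to $V\otimes\mathbb C$, so $2V$ is $EO$-orientable. The obstruction to orienting $V$ lies in the group of maps from $X$ to the simply connected cover of $BGL_1EO$. That group is $p$-local, so the obstruction vanishes.
\end{proof}

\noindent For manifolds, this gives a recognition principle:
\begin{quote}
\emph{If a closed stably almost complex manifold has torsion-free cohomology and its first $n$ Chern classes vanish, then it satisfies Poincar\'e duality in every higher real $K$-theory of height $n$, at every prime.}
\end{quote}

\section{Examples} \label{sec-examples}

Table~\ref{table-chart} lists some higher real $K$-theories. For each one it gives the least level of Wilson structure that yields an orientation, and the class that obstructs the level below. The last column gives a connected cover of $BO$ that orients the theory, where one exists.

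\begin{table}[ht]
\centering
\caption{Orientations of higher real $K$-theories.} \label{table-chart}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$p$ & $n$ & $G$ & Least level & Obstruction below & Connected cover \\ \hline
$2$ & $1$ & $C_2$ & $2$ & $s_1$ & $BSpin$ \\ \hline
$2$ & $2$ & $Q_8$ & $3$ & $s_3$ & $BString$ \\ \hline
$3$ & $2$ & $C_3$ & $3$ & $s_2$ & $BString$ \\ \hline
$2$ & $3$ & $C_2$ & $4$ & $s_7$ & None \\ \hline
$2$ & $4$ & $C_8$ & $5$ & $s_{15}$ & None \\ \hline
$3$ & $4$ & $C_3$ & $5$ & $s_8$ & None \\ \hline
$5$ & $4$ & $C_5$ & $5$ & $s_4$ & None \\ \hline
$3$ & $6$ & $C_9$ & $7$ & $s_{26}$ & None \\ \hline
\end{tabular}
\end{table}

The first three rows are classical. The spaces $BSU=BU\langle4\rangle$ and $BU\langle 6\rangle$ have torsion-free, even homology~\cite{ahs}, and the fiber of $MU\ra ku$ has even homotopy groups. So the map of spaces $W(k)\ra BU\langle 2k\rangle$ has a section for $k=2$ and $k=3$. Theorem~\ref{thm-main} thus gives Thom classes for $BSU$ at height one and for $BU\langle 6\rangle$ at height two, without using Clifford algebras or elliptic curves.

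The fourth row answers the question about $\A(3)$. At height three and the prime $2$, a level $4$ Wilson structure gives both duality over $\A(3)$ and duality in $E^{hC_2}$. A 5-brane structure gives the first of these but, by Proposition~\ref{prop-whitehead}, does not orient $E^{hC_2}$. The fifth row concerns the group $C_8$ at height four, familiar from the Kervaire invariant problem. There a level $5$ structure suffices, and level $4$ does not.

Spheres give an application to Hurewicz images. For $j>n$, Proposition~\ref{prop-chern} applies to every complex bundle on $S^{2j}$. Hence the composite
\[
\pi_{2j}BU\xrightarrow{\ J\ }\pi_{2j-1}S\ra\pi_{2j-1}E^{hG}
\]
is zero for all $j>n$ and all finite $G$.

Finally, there are explicit manifolds on both sides of the bound. Suppose that $p$ divides $|G|$. Let $X=U(N)/T$ be the manifold of complete flags, with $N\geq k+p^d$, and form $V_k$ from its first $k$ tautological line bundles. Represent $V_k$ stably by a real vector bundle with a nowhere zero section, and let $M_k$ be the sphere bundle. Since $X$ is stably parallelizable, the stable tangent bundle of $M_k$ is the pullback of $V_k$. Thus $M_k$ has a Wilson structure of level $k$, and it is $EO$-orientable if $k\geq n+1$.

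The monomials $x_1^{j_1}\cdots x_k^{j_k}$ with $j_i\leq N-i$ are linearly independent in $H^\ast(X;\F_p)$. So for $k\leq n$, the proof of Corollary~\ref{cor-sharp} shows that $s_{p^d-1}(V_k)$ is nonzero on $X$. An orientation of $M_k$ would restrict along the section to an orientation of $V_k$, which Proposition~\ref{prop-obstruction} rules out. Therefore $M_k$ is $EO$-orientable if and only if $k\geq n+1$.

\appendix
\setcounter{section}{1}
\setcounter{thm}{0}

\section*{Appendix. Homomorphisms out of a formal group}

Let $B=BP^\ast\otimes\kappa=\kappa[v_1,v_2,\dots]$, where the Araki generator $v_i$ has weight $1-p^i$. Let $F$ be the universal $p$-typical formal group law over $B$. As in Proposition~\ref{prop-projective}, let $A=\bigoplus_k A_k$ be the graded $B$-algebra classifying homomorphisms $b\colon\Gamma\ra F$, with the coefficients of $b$ in weight $1$. Let $I\subset A$ be the ideal generated by those coefficients. Fix $g\in\Aut(\Gamma)$ of order $p$, and let $C_p=\langle g\rangle$ act on $A$ by precomposition.

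We write $\tate$ for the Tate cohomology of $C_p$ with coefficients in a module or a bounded complex. Every $\kappa C_p$-module is a sum of cyclic modules, so a module is free exactly when its Tate cohomology vanishes. Our goal is to prove that $A_k$ is free for $k\geq n$.

We begin with a presentation of $A$, using Cartier theory~\cite{zink}. The $p$-typical curves in $F$ are the series
\[
b(x)={\sum_{l\geq0}}^F\,b_lx^{p^l}.
\]
They form the Cartier module of $F$. On this module the operator $\VV b(x)=b(x^p)$ is injective, and $\FF\VV=\VV\FF=p$ because we are in characteristic $p$. The Cartier module of $\Gamma$ has one generator, subject to the relation $\FF=\VV^{n-1}$. So the homomorphisms $\Gamma\ra F$ are the curves with $\FF b=\VV^{n-1}b$, or equivalently with $pb=\VV^nb$. Define polynomials $r_j$ by
\[
pb-\VV^nb={\sum_{i\geq1,\,l\geq0}}^{\!\!\!F}\ v_ib_l^{p^i}x^{p^{i+l}}\ -_F\ {\sum_{l\geq0}}^F\,b_lx^{p^{l+n}}={\sum_{j\geq1}}^F\,r_jx^{p^j}.
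\]
Then $A=B[b_0,b_1,\dots]/(r_1,r_2,\dots)$. Each $r_j$ has weight $1$ and lies in the ring
\[
S(j)=\kappa[v_1,\dots,v_j,b_0,\dots,b_{j-1}].
\]

Modulo degree greater than $p^i$, the law $F$ involves only $v_1,\dots,v_i$. With this in mind, the following three properties can be read from the defining formula. We set $b_l=0$ for $l<0$.
\begin{enumerate}
\item Modulo $(b_0,b_1,\dots)^2$, we have $r_j=-b_{j-n}$.
\item Modulo $(b_0,\dots,b_{l-1})$, we have $r_j=0$ for $j\leq l$. For $i\geq1$, the class of $r_{l+i}$ is $v_ib_l^{p^i}$ plus a polynomial in $v_1,\dots,v_{i-1}$ and the $b$'s.
\item Modulo $(v_1,\dots,v_n,b_0,\dots,b_{l-1})$, we have $r_j=0$ for $j<l+n$, and $r_{l+n}=-b_l$.
\end{enumerate}

Put $A(s)=S(s)/(r_1,\dots,r_s)$, so that $A=\operatorname{colim}A(s)$. The ring $A(s)$ classifies maps from the Cartier module of $\Gamma$ to the Cartier module of $F$ modulo $\VV^s$. Hence $C_p$ acts on $A(s)$, compatibly with its action on $A$. Explicitly, an element of $C_p$ sends $b$ to $\sum_i\VV^i[t_i]b$ for some $t_i\in\kappa$ with $t_0=1$. It therefore sends $b_l$ to $b_l$ plus an element of the ideal $(b_0,\dots,b_{l-1})$. The linear part of that element is a $\kappa$-linear combination of $b_0,\dots,b_{l-1}$.

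\begin{lem} \label{lem-regular}
The sequence $r_1,\dots,r_s$ is regular in $S(s)$.
\end{lem}

\begin{proof}
Since $S(s)$ is Cohen--Macaulay, it suffices to show that the zero locus of each initial segment $r_1,\dots,r_j$ has codimension at least $j$. The locus $b_0=\dots=b_{j-1}=0$ has codimension $j$. The rest is covered by the strata $b_0=\dots=b_{l-1}=0$, $b_l\neq0$, with $l<j$. On such a stratum, property (2) shows that the equations $r_{l+1}=\dots=r_j=0$ determine $v_1,\dots,v_{j-l}$ in terms of the $b$'s. The codimension is again $l+(j-l)=j$.
\end{proof}

Write $N(a)=\prod_ig^i(a)$ for the norm and $\operatorname{tr}(a)=\sum_ig^i(a)$ for the trace.

\begin{lem} \label{lem-norm}
If $a\in I$, then $N(a)$ lies in $\operatorname{tr}(A)$.
\end{lem}

\begin{proof}
The quotient of $A$ by the ideal generated by all the elements $g(a)-a$ classifies homomorphisms with $b\circ g=b$, that is, with $b\circ(g-1)=0$. The power series $g-1$ is nonzero and has coefficients in the field $\kappa$, so this forces $b=0$. Hence the elements $g(a)-a$ generate $I$.

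The traces form an ideal in the ring of invariants. Modulo this ideal, the norm is a ring homomorphism from $A$. It takes the same value on $g(a)$ as on $a$, so it vanishes on $I$.
\end{proof}

\begin{lem} \label{lem-large}
If $k>(n-1)p$, then $A_k$ is a free $\kappa C_p$-module.
\end{lem}

\begin{proof}
Every class in $\tate(A_k)$ comes from $\tate(A(s)_k)$ for some $s\geq n$. So it suffices to show that $\tate(A(s)_k)\ra\tate(A_k)$ is zero.

For $0\leq l<s$, let $z_l=N(b_l)\in A(s)$, an invariant element of weight $p$. Let $D'$ be the Koszul complex of $A(s)$ on the last $n-1$ of these elements, $z_{s-n+1},\dots,z_{s-1}$. Let $D$ be the Koszul complex on all of them. These are bounded complexes of graded $C_p$-modules, and there is a commutative diagram
\[
\begin{array}{ccccc}
A(s)&\ra&D'&\ra&D\\
\downarrow&&&&\downarrow\\
A&&\longrightarrow&&D\otimes_{A(s)}A .
\end{array}
\]

The bottom map is injective on Tate cohomology. Indeed, each $z_l$ is a trace in $A$ by Lemma~\ref{lem-norm}. Multiplication by a trace on a complex of equivariant $A$-modules factors through an induced complex, so it is zero on Tate cohomology. The map from such a complex to the cone of $z_l$ is therefore injective on Tate cohomology. The bottom map is a composite of $s$ maps of this kind.

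It remains to show that $D'\ra D$ is zero on Tate cohomology in weight $k$. We complete at the invariant ideal $(b_0,\dots,b_{s-1})$, one weight at a time. This operation is exact on finitely generated graded $S(s)$-modules. Since $z_l\equiv b_l^p$ modulo $(b_0,\dots,b_{l-1})$, the homology of $D$ is killed by a power of the ideal. So $D$ maps quasi-isomorphically to its completion. It is thus enough to show that the completion of $D'$ is acyclic in weight $k$, and for this we may forget the group action.

By Lemma~\ref{lem-regular}, the completion of $D'$ is quasi-isomorphic to the Koszul complex of the completion of $S(s)$ on $r_1,\dots,r_s$ and lifts of $z_{s-n+1},\dots,z_{s-1}$. By property (1), the initial forms of $r_n,\dots,r_s$ are $-b_0,\dots,-b_{s-n}$. The lift of $z_l$ can be chosen so that its initial form is a product of $p$ linear forms, each equal to $b_l$ plus a combination of earlier variables. These $s$ initial forms are a regular sequence in $S(s)$. So the corresponding $s$ elements are a regular sequence in the completion. The quotient by them is free over $\kappa[v_1,\dots,v_s]$ on the monomials in $b_{s-n+1},\dots,b_{s-1}$ with all exponents less than $p$. This quotient vanishes in weights above $(n-1)(p-1)$.

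The remaining elements $r_1,\dots,r_{n-1}$ contribute $n-1$ Koszul generators of weight $1$. Hence the homology vanishes in weights above $(n-1)(p-1)+(n-1)=(n-1)p$.
\end{proof}

\begin{thm} \label{thm-free}
If $k\geq n$, then $A_k$ is a free $\kappa C_p$-module.
\end{thm}

\begin{proof}
Consider the Koszul complex of $A$ on the invariant elements $v_1,\dots,v_n$, and put $\overline B=B/(v_1,\dots,v_n)$. By Lemma~\ref{lem-regular}, this complex is quasi-isomorphic to the Koszul complex of $\overline B[b_0,b_1,\dots]$ on $r_1,r_2,\dots$. By property (3), the elements $r_1,\dots,r_{n-1}$ are zero in that ring, and $r_n,r_{n+1},\dots$ is a regular sequence with quotient $\overline B$. The homology is therefore an exterior algebra over $\overline B$ on $n-1$ classes of weight $1$. In particular, it vanishes in weights $k\geq n$.

In such a weight, the Koszul complex is a finite exact sequence of $\kappa C_p$-modules
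\[
0\ra A_{k+\sum_i(p^i-1)}\ra\cdots\ra\bigoplus_{i=1}^nA_{k+p^i-1}\ra A_k\ra0 .
\]
Every term other than $A_k$ is a sum of modules $A_{k'}$ with $k'>k$. If all of those are free, then the Tate cohomology of $A_k$ vanishes, and $A_k$ is free as well. The theorem follows by descending induction from Lemma~\ref{lem-large}.
\end{proof}

\end{document}
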